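\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\def\Z{\mathbb{Z}} \def\R{\mathbb{R}} \def\C{\mathbb{C}} \def\Q{\mathbb{Q}}
\def\D{\mathbb{D}} \def\T{\mathbb{S}^1}
\def\e{\varepsilon}
\DeclareMathOperator{\area}{area} \DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re} \DeclareMathOperator{\im}{Im}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\begin{document}

\title[Angular ergodicity for billiards]{Holomorphic Motions and Angular
Ergodicity for Polygonal Billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every irrational right triangle, isosceles triangle or parallelogram we
prove that in almost every direction the billiard flow is ergodic on its
invariant surface, which has infinite area and infinite genus. No Diophantine
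or genericity assumption is made on the table.
\end{abstract}
\maketitle

\section{Introduction}

The directions taken by a billiard orbit in a polygon $Q$ lie in one orbit
$G\theta$ of the linear group $G$ generated by the reflections in the sides.
The phase space therefore splits into invariant surfaces $Q\times G\theta$,
each carrying an invariant area. For a rational polygon these surfaces are
compact, and in 1986 Kerckhoff, Masur and Smillie proved that the flow is
ergodic on almost all of them \cite{KMS}. For an irrational polygon they have
infinite area and infinite genus \cite{V}, and even recurrence is in question.
Following work of Cipra, Hanson and Kolan \cite{CHK}, Gutkin and Troubetzkoy
showed that in right triangles and generalized parallelograms almost every
orbit in any given direction comes back to that direction \cite{GT}. Schmeling
and Troubetzkoy bounded the lower box dimension of the exceptional set by one
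half \cite{ST}, and for right triangles Troubetzkoy later proved the uniqueness
of the escaping orbits \cite{Tr}. These theorems on angular recurrence say that
orbits come back. They leave open how the returns are distributed, that is,
whether the theorem of Kerckhoff, Masur and Smillie survives for irrational
tables.

In Theorem~\ref{main} we prove that it does for \emph{every} irrational right
triangle, isosceles triangle and parallelogram: for almost every $\theta$ the
billiard flow on $Q\times G\theta$ is ergodic with respect to its infinite
area. Thus the map of first return to the direction $\theta$ is ergodic, and a
typical orbit spends asymptotically equal times in any two of the infinitely
many directions available to it. As far as we know, these are the first
irrational polygons for which almost every invariant surface is shown to be
ergodic. Right triangles also describe two elastic point masses on a segment,
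for which the numerical work \cite{WCP} had suggested that orbits stay
localized among the available directions.

Recent preprints \cite{O1,O2} prove ergodicity and weak mixing of irrational
triangles in the three-dimensional phase space. There each invariant surface
is a null set and the partition into surfaces is not measurable, so these
statements do not give ergodicity on a surface. Theorem~\ref{main}, on the
other hand, implies three-dimensional ergodicity of our tables at once. We do
not use \cite{O1,O2}. Among surfaces of infinite area, ergodicity in almost
every direction is known for certain periodic ones \cite{HHW,HW,RT} and for
generic staircases \cite{MT}. Fr\k{a}czek and Ulcigrai showed that it can fail
for recurrent periodic surfaces \cite{FU}. Our surfaces are not periodic under
translations, so the method of essential values is not available.

The proof rests on the approximation of $\theta$ by periodic directions and has
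three parts. In Theorem~\ref{slow} we show that in time $T$ a typical orbit
moves by only $O(\log T)$ steps through the available directions. In
Theorem~\ref{many} we show that the squared widths of the periodic cylinders of
length at most $T$ add up to order $\log T$. Both theorems come from
uniformizing the affine deformations of a planar quotient of the invariant
surface. Finally, functions supported on different cylinders are orthogonal for
the Dirichlet integral. Bessel's inequality and the two theorems then force
most cylinders to be equidistributed.

Several ideas are borrowed. The central symmetry which gives the planar
quotient was exploited in \cite{Tr}. Detecting cylinders by averaging a
potential over a Teichm\"uller disc is an idea of Eskin, Kontsevich and Zorich
\cite{EKZ}. The induction in Lemma~\ref{short} is modelled on the nondivergence
arguments of \cite{KMS,MW}, and directions well approximated by cylinders were
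used to prove ergodicity in \cite{HW}.

Section~\ref{prelim} collects background on function theory and on the
invariant surface. Section~\ref{function} contains the function theoretic
estimates, and Section~\ref{billiard} the statements and proofs of the billiard
theorems.

The planar quotient is essential to our argument. We make no claim about other
triangles, or about generalized parallelograms with more than four sides.

\section{Preliminaries}\label{prelim}

We write $a\lesssim b$ or $a=O(b)$ for a bound whose constant depends only on
the table; any further dependence is shown by a subscript. The Lebesgue measure
$d\theta$ on $\T$ has mass one, $|E|$ is the measure of $E\subset\T$, and $\D$
is the unit disc.

\subsection{Function theory}

We use three classical facts.

If $\nu$ is measurable on $\C$ with $|\nu|\le1$, then for $\tau\in\D$ there is
a unique quasiconformal homeomorphism of $\C$ which fixes $0$ and $1$ and has
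Beltrami coefficient $\tau\nu$. It is jointly continuous in $\tau$ and the
point, and holomorphic in $\tau$ \cite{AB}.

If $g$ is univalent on $\D$, then $g(\D)$ contains the disc of radius
$|g'(0)|/4$ about $g(0)$, and
\begin{equation}\label{koebe}
\dist(g(\xi),\partial g(\D))\ge \tfrac1{16}|g'(0)|(1-|\xi|)^2 .
\end{equation}
These estimates of Koebe, and the area theorem, can be found in \cite{D1}.

If $g$ is holomorphic near $\overline\D$ and $g(0)=0$, then Kolmogorov's
inequality \cite{Z} says that
\begin{equation}\label{kolm}
|\{\theta:|g(e^{i\theta})|>\e\}|\lesssim \e^{-1}\int|\re g(e^{i\theta})|\,d\theta .
\end{equation}

\subsection{The invariant surface}\label{surface}

Let $Q$ be a parallelogram with angles $\alpha\notin\pi\Q$ and
$\beta=\pi-\alpha$. Put $e_n=l_ne^{in\alpha}$, where $l_n$ takes alternately
the two side lengths, and let
$$Q_n=\{se_n+ue_{n+1}:0\le s,u\le1\},\qquad n\in\Z .$$
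The reflection $se_n+ue_{n+1}\mapsto se_{n+2}+ue_{n+1}$ maps $Q_n$ to
$Q_{n+1}$, and it acts as a translation on each of the two sides parallel to
$e_{n+1}$. Glue along these sides and delete the vertices. The result is a
translation surface $M$. For all but countably many $\theta$, the straight line
flow $\phi^\theta_s$ on $M$ is isomorphic to the billiard flow on
$Q\times G\theta$.

Four copies of a right triangle, or two copies of an isosceles triangle, form a
rhombus. The surface $M$ of this rhombus is tiled by mirror images of the
triangle. Folding maps it onto the invariant surface of the triangle and
respects the flows and the null sets. Hence \emph{it suffices to treat
parallelograms}.

We write $n(x)=n$ for $x\in Q_n$, with either choice on a common side, and call
$n(x)$ the level of $x$. Let $M_N=\bigcup_{|n|\le N}Q_n$. A straight segment of
length $s$ meets $O(1+s)$ levels, because near a vertex it subtends an angle
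less than $\pi$.

Multiplication by $e^{2i\alpha}$ defines an isometry $\gamma$ of $M$ which
takes $Q_n$ to $Q_{n+2}$. It acts on $M\times\T$ by
$(x,\theta)\mapsto(\gamma x,\theta+2\alpha)$. This action commutes with the
flow and preserves $\mu=\area\times d\theta$. Put $F=Q_0\cup Q_1$. For a
$\gamma$-invariant set $E\subset M\times\T$ we write
$\bar\mu(E)=\mu(E\cap(F\times\T))$. The measure $\bar\mu$ is flow invariant.

The central symmetries of the $Q_n$ fit together to an involution $\iota$ of
$M$, whose fixed points are the centers. Let $S=M/\iota$. It has flat charts
$z$, defined up to $\pm z+c$, away from the images of the centers. We call
these images \emph{poles}; they have cone angle $\pi$. Each $Q_n/\iota$ is a
disc with two sides and two deleted vertices $A$ and $B$, of angles $\alpha$
and $\beta$. These discs are glued in a row, so $S$ is homeomorphic to the
plane. Functions on $S$ will also be regarded as functions on $M$.

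Scale $Q$ to be large. The points of $S$ at distance less than $1$ from $A$
then form a copy of the universal cover of the punctured unit disc, with a
coordinate $w=\log z$, $\re w<0$. The same holds for $B$. We call these two sets
the \emph{cusps} and $-\re w$ the \emph{depth}. Points outside the cusps have
depth $0$. We also fix a small closed disc $X$ inside $Q_0/\iota$, away from the
pole and the cusps.

The quotient $S/\gamma$ is conformally a twice punctured sphere. Thus there is
a conformal isomorphism $\zeta_0:S\to\C$ with $\zeta_0\circ\gamma=\zeta_0+2$.
Comparing local coordinates at the two punctures gives
\begin{equation}\label{zeta}
\zeta_0=-iw/\alpha+O(1)\ \text{ at }A,\qquad
\zeta_0=iw/\beta+O(1)\ \text{ at }B,
\end{equation}
and everywhere $\zeta_0(y)=n(y)+O(1+\text{depth of }y)$.

\subsection{Cylinders}

A \emph{cylinder} of $M$ is a maximal open annulus $C$ filled by parallel
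closed geodesics. It has a length $\ell_C$, a width $h_C$, a direction
$\theta_C$ modulo $\pi$, and a modulus $m_C=h_C/\ell_C$. It meets finitely many
levels and has a vertex on each of its two sides. Clearly $h_C\lesssim1$ and
$\ell_C\gtrsim1$. Fix $0<\kappa\le1/4$ with $\kappa m_C\le1/4$ for all $C$. Let
$I_C$ be the set of directions within $\kappa m_C$ of $\theta_C$ modulo $\pi$,
so that $|I_C|$ is a constant multiple of $m_C$. Let $\mathcal C_j$ be the set
of cylinders with $2^j\le\ell_C<2^{j+1}$.

\begin{lemma}\label{disjoint}
For each $j$ the sets $C\times I_C$, $C\in\mathcal C_j$, are disjoint. Every
cylinder is $\iota$-invariant and contains a center. Moreover
\begin{equation}\label{dyadic}
\sum_{C\in\mathcal C_j/\gamma}h_C^2\lesssim1,\qquad
\sum_{C\in\mathcal C_j/\gamma}m_C\lesssim1 .
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $(x,\theta)$ belongs to the sets of two different cylinders
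$C,C'\in\mathcal C_j$, with $h_C\ge h_{C'}$. They are not parallel, so the
closed geodesic of $C'$ through $x$ crosses $C$ completely. This gives
$h_C\le\ell_{C'}\kappa(m_C+m_{C'})\le3\kappa h_C$, which is false.

If $\iota C\ne C$, then $C$ embeds in the plane $S$ and its core bounds a
compact disc. The inner side of $C$ then has no vertex, a contradiction. So
$\iota$ acts on $C$ with derivative $-1$, and it has a fixed point there.

Since $h_C^2=m_C\area(C)$, the first sum is a constant multiple of
$\bar\mu(\bigcup C\times I_C)$. For the second sum, represent each
$\gamma$-orbit by a cylinder through the center of $Q_0$ or $Q_1$, and use the
disjointness at these two points.
\end{proof}

Let $y\in(0,h_C)$ be the transverse coordinate of $C$. Put
$u_C=\sin(\pi y/h_C)$ on $C$ and $u_C=0$ elsewhere. We write
$\langle\psi,u\rangle=\int_M\psi u$.

\begin{lemma}\label{bessel}
If $\psi$ is a bounded real measurable function, supported in some $M_N$, with
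$\int\psi=0$, then $\sum_Cm_C\langle\psi,u_C\rangle^2<\infty$.
\end{lemma}

\begin{proof}
The function $u_C$ is Lipschitz and $\int|\nabla u_C|^2=\pi^2/(2m_C)$. We claim
that $\int\nabla u_C\cdot\nabla u_{C'}=0$ for $C\neq C'$. Parallel cylinders
are disjoint. If $C$ and $C'$ are not parallel, then along each closed geodesic
of $C$ the integrand is a constant multiple of the derivative of $u_{C'}$ along
that geodesic. So its integral vanishes.

The Poincar\'e inequality on $M_N$, a finite chain of parallelograms glued
along sides, gives $|\langle\psi,u\rangle|\lesssim_\psi\|\nabla u\|_2$. Apply
it to a finite sum $u=\sum m_C\langle\psi,u_C\rangle u_C$. The corresponding
partial sum $\Sigma$ of our series satisfies
$\Sigma\lesssim_\psi\Sigma^{1/2}$.
\end{proof}

\subsection{Affine deformations}

For $\tau\in\D$ the charts $z_\tau=z+\tau\bar z$ define new conformal
structures on $M$ and $S$. The \emph{$\tau$-metric} gives a vector $v$ the
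length
$$|v|_\tau=|v+\tau\bar v|\,(1-|\tau|^2)^{-1/2}.$$
Its area, straight lines and cylinders are those of the original metric. For
$$\tau(t,\theta)=-e^{2i\theta}\tanh t$$
it multiplies lengths in the direction $\theta$ by $e^{-t}$, and lengths in the
perpendicular direction by $e^t$. The modulus of a cylinder in the
$\tau$-metric is
\begin{equation}\label{poisson}
m_C(\tau)=m_C\,\frac{1-|\tau|^2}{|1+\tau e^{-2i\theta_C}|^2},
\end{equation}
which is a harmonic function of $\tau$.

By \cite{AB} the map $\zeta_0$ extends to a family of homeomorphisms
$\zeta_\tau:S\to\C$, conformal in the charts $z_\tau$, such that
$\tau\mapsto\zeta_\tau(y)$ is holomorphic for every $y$. Away from the poles
$\zeta_\tau$ is locally a holomorphic function of the pair $(\tau,z_\tau)$.
Indeed, its value at $z_\tau=a$ is
$\frac1{2\pi i}\oint\zeta_\tau(y)(z_\tau(y)-a)^{-1}dz_\tau(y)$, where $y$ runs
over a fixed small loop.

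In each cusp $w_\tau=w+\log(1+\tau e^{\bar w-w})$ is a conformal coordinate for
the new structure. The map $w\mapsto w_\tau$ is a homeomorphism of $\C$, since
it lifts a linear map of the punctured plane. We have
\begin{equation}\label{shift}
|\re w_\tau-\re w|\le3t\qquad\text{if }t\ge4\text{ and }|\tau|<\tanh(t+2).
\end{equation}

\section{Function theoretic results}\label{function}

\subsection{A coordinate which hardly moves}

We begin with a stable form of Lavrentiev's inequality for two disjoint
domains, in the spirit of Teichm\"uller's Modulsatz.

\begin{lemma}\label{two}
Let $g_0(\xi)=\sum_{k\ge1}c_k\xi^k$ be univalent on $\D$ and let
$g_\infty(\xi)=\xi+\sum_{k\ge0}b_k\xi^{-k}$ be univalent on $|\xi|>1$. Suppose
that their images are disjoint. Then $\delta=-\log|c_1|\ge0$. If
$0<\eta\le1/2$ and $Z\in\C$ belongs neither to $g_0(\{|\xi|<1-\eta\})$ nor to
$g_\infty(\{|\xi|^{-1}<1-\eta\})$, then
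$$\big|\log|Z|\big|\lesssim(\delta+\eta)^{1/3}+\delta .$$
\end{lemma}

\begin{proof}
The complement of the image of $g_\infty$ has area $\pi(1-\sum k|b_k|^2)$. It
contains $g_0(\D)$, which has area $\pi\sum k|c_k|^2$. Hence $\delta\ge0$ and
$$\sum_{k\ge1}k|b_k|^2+\sum_{k\ge2}k|c_k|^2\le1-|c_1|^2\le2\delta .$$
Koebe's theorem for $g_0(\xi)$ and $1/g_\infty(1/\xi)$ on $|\xi|<1/2$ gives
$|c_1|/8\le|Z|\le8$. This proves the lemma unless $\rho=(\delta+\eta)^{1/3}$ is
small.

If $\rho$ is small, the Cauchy--Schwarz inequality bounds both
$|g_0(\xi)-c_1\xi|$ on $|\xi|=1-\rho$ and $|g_\infty(\xi)-\xi-b_0|$ on
$|\xi|^{-1}=1-\rho$ by $(2\delta\log\frac1\rho)^{1/2}\lesssim\rho$. By the
argument principle the two sets in the statement contain, respectively,
$\{|Z|<1-O(\rho)\}$ and $\{|Z-b_0|>1+O(\rho)\}$. They are disjoint, so
$b_0=O(\rho)$, and the lemma follows.
\end{proof}

We apply this to the two cusps. Let $t\ge4$ and $L\ge K_0t$, where $K_0$ is a
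large constant, and let $|\tau|<\tanh(t+2)$. By \eqref{shift} each cusp
contains the whole half plane $\re w_\tau<-3t$. Call these half planes $U_A$
and $U_B$. They are mapped onto $\D$ by
$$\xi_A=\frac{w_\tau+3t+\alpha L}{w_\tau+3t-\alpha L},\qquad
\xi_B=\frac{w_\tau+3t+\beta L}{w_\tau+3t-\beta L}.$$
Note that
\begin{equation}\label{xi}
1-|\xi_B|^2=\frac{4\beta L\,|\re w_\tau+3t|}{|w_\tau+3t-\beta L|^2},
\end{equation}
and similarly for $\xi_A$. Let $a(\tau)$ and $b(\tau)$ be the values of
$\zeta_\tau$ at $\xi_A=0$ and at $\xi_B=0$. Put
$$Z_\tau=\lambda(\tau)\,\frac{\zeta_\tau-b(\tau)}{\zeta_\tau-a(\tau)},$$
where $\lambda(\tau)$ is chosen so that $\xi_AZ_\tau\to1$ as $\xi_A\to0$. This
is a conformal embedding of $S$, with its $\tau$-structure, into the Riemann
sphere.

The maps $g_0:\xi_B\mapsto Z_\tau$ and $g_\infty:1/\xi_A\mapsto Z_\tau$ are as
in Lemma~\ref{two}. The functions $a,b,\lambda,c_1$ are holomorphic in $\tau$,
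and $\lambda,c_1$ do not vanish. Therefore $\delta(\tau)=-\log|c_1(\tau)|$ is a
nonnegative \emph{harmonic} function.

Let $S'$ be the set of points of depth at most $8t$. For $y\in S'$ the function
$\tau\mapsto Z_\tau(y)$ is holomorphic, and it omits $0$ and $\infty$ by
\eqref{shift}. Define
$$G_\tau(y)=\log\frac{Z_\tau(y)}{Z_0(y)},\quad G_0=0,\qquad
\Phi(\tau)=\delta(\tau)+\sup_{y\in S'}|G_\tau(y)| .$$
Let $\Omega\subset S$ be the interior of the compact set of points with
$|n|\le L$ and depth at most $7t$.

\begin{proposition}\label{coord}
If $K_0$ is large enough, then the following hold.

(a) There is $\lambda_0$ of modulus one such that for all $y\in S'$
$$\Big|Z_0(y)-\lambda_0\frac{n(y)+iL}{n(y)-iL}\Big|\le\frac1{100}.$$

(b) For each $y\in S'$ we have
$|\{\theta:|G_{\tau(t,\theta)}(y)|>\frac1{10}\}|\lesssim(t/L)^{1/3}$.

(c) The function $\Phi$ is continuous and subharmonic, and
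$$\int\Phi(\tau(t,\theta))\,d\theta\lesssim t\,(t/L)^{1/3}.$$

(d) Suppose that $|\tau|\le\tanh t$ and $\Phi(\tau)\le\frac1{10}$. Then for
$x\in X$ the disc of radius $L^{-3}$ about $Z_\tau(x)$ lies in
$Z_\tau(\Omega)$. On $\Omega$ the derivative of $Z_\tau$ in the $\tau$-metric
is $O(e^{8t})$.
\end{proposition}

\begin{proof}
Let $R_A$ and $R_B$ be the conformal radii of $\zeta_0(U_A)$ at $a(0)$ and of
$\zeta_0(U_B)$ at $b(0)$. By \eqref{zeta} we have $a(0)=iL+O(t)$ and
$b(0)=-iL+O(t)$. Comparison with half planes gives $R_A,R_B=2L+O(t)$. Since
$$|\lambda(0)|=\frac{R_A}{|a(0)-b(0)|},\qquad
|c_1(0)|=\frac{R_AR_B}{|a(0)-b(0)|^2},$$
we get $|\lambda(0)|=1+O(t/L)$ and $\delta(0)\lesssim t/L$. On $S'$ we have
$\zeta_0=n+O(t)$, and (a) follows.

By \eqref{shift} and \eqref{xi}, a point of $S'$ which lies in $U_A$ or $U_B$
has $1-|\xi|\lesssim t/L$. Lemma~\ref{two} gives, for all $y\in S'$,
$$\big|\log|Z_\tau(y)|\big|\lesssim
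E(\tau):=(\delta(\tau)+t/L)^{1/3}+\delta(\tau).$$
As $\delta$ is harmonic, concavity shows that the mean of $E$ on every circle
about $0$ is $O((t/L)^{1/3})$. Now (b) follows from \eqref{kolm}.

The holomorphic functions $\tau\mapsto G_\tau(y)$ vanish at $0$ and have
locally uniformly bounded real parts. So they are equicontinuous, and $\Phi$ is
continuous and subharmonic. Normalize the hyperbolic metric of $\D$ so that
$s\mapsto\tau(s,\theta)$ has unit speed. For $0\le s\le t$, Harnack's
inequality for $\delta$ shows that $E\lesssim E(\tau(s,\theta))$ on the unit
ball about $\tau(s,\theta)$. The gradient estimate for the harmonic function
$\log|Z_\tau(y)|$ then gives
$|\partial_sG_{\tau(s,\theta)}(y)|\lesssim E(\tau(s,\theta))$, uniformly in
$y$. Integration in $s$ and $\theta$ proves (c).

Under the assumptions of (d) we have $|Z_\tau-Z_0|\le0.11$ and
$1/2\le|Z_\tau|\le2$ on $S'$. For the first claim it suffices to show that
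$|Z_\tau(y)-Z_\tau(x)|\gtrsim L^{-2}$ for $y\in\partial\Omega$. If
$|n(y)|=L+O(1)$, this follows from (a). Otherwise $y$ has depth $7t$. If $y$
lies in the cusp at $B$, then $y\in U_B$, and $1-|\xi_B(y)|\gtrsim1/L$ by
\eqref{shift} and \eqref{xi}. Since $x\notin U_B$, the bound follows from
\eqref{koebe}. In the cusp at $A$ use $1/Z_\tau$ in the same way.

Finally, the $\tau$-disc of radius $e^{-8t}/2$ about a lift of any $y\in\Omega$
is immersed in $M$ and projects into $S'$. Cauchy's estimate on this disc gives
the second claim.
\end{proof}

\subsection{A small derivative implies a wide cylinder}

Let $P$ be a holomorphic function on $\D$ with simple zeros and $P(0)\neq0$.
The differential $dZ^2/P(Z)$ defines the flat metric $|P|^{-1/2}|dZ|$, with
cone angle $\pi$ at the zeros. Let $d$ be the infimum of $1$ and the lengths of
the straight segments from $0$ to a zero. Consider the flat cylinders in the
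double cover branched at the zeros which contain a preimage of $0$. Let
$\mathfrak m$ be the supremum of their moduli, or $0$ if there are none.

\begin{lemma}\label{local}
Let $t$ be large and suppose that $|P|\le e^{17t}$ and
$\int_\D|P|^{-1}\le t^8$. Then
$$-\tfrac12\log|P(0)|\le\sigma_*+4\mathfrak m+2\log(1/d)+O(\log t),$$
where $\sigma_*\le18t$. Moreover $\sigma_*\le t/2$, unless some circle about
$0$ avoids the zeros, surrounds between $3$ and $74$ of them, and has flat
length less than $e^{-t/20}$.
\end{lemma}

\begin{proof}
We use the maximal term of $P=\sum a_kZ^k$, as in Wiman--Valiron theory. For
$\sigma>0$ let $k(\sigma)$ be the largest $k$ which maximizes
$|a_k|e^{-k\sigma}$, and put
$$\Lambda(\sigma)=-\sigma-\tfrac12\log\max_k|a_k|e^{-k\sigma}.$$
The function $k(\sigma)$ is nonincreasing, and $\Lambda$ is piecewise linear
with slope $k(\sigma)/2-1$. On $|Z|\le e^{-\sigma}/2$ the function $|P|$ is at
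most twice the maximal term. So the integral bound gives
\begin{equation}\label{Lam}
\Lambda(\sigma)\le O(\log t).
\end{equation}
Since $|a_k|\le e^{17t}$, it follows that
\begin{equation}\label{index}
(k(\sigma)-2)\,\sigma\le18t .
\end{equation}
If $k(\cdot)$ has the constant value $k$ on $(\sigma-10,\sigma+10)$, then on
$|Z|=e^{-\sigma}$ the $j$th term is at most $e^{-10|j-k|}$ times the $k$th.
Hence
\begin{equation}\label{mono}
|P(Z)/(a_kZ^k)-1|<10^{-4}\qquad\text{for }|Z|=e^{-\sigma}.
\end{equation}
This circle then surrounds exactly $k$ zeros and has flat length
$O(e^{\Lambda(\sigma)})$.

Let $\sigma_j=\inf\{\sigma>0:k(\sigma)<j\}$, so that
$\sigma_3\le\sigma_2\le\sigma_1$, and take $\sigma_*=\sigma_3$. By
\eqref{index} we have $\sigma_3\le18t$. Suppose that $\sigma_3>t/2$. On
$[t/4,3t/8]$ we then have $3\le k(\sigma)\le74$ and
$\Lambda(\sigma)\le\Lambda(t/2)-t/16$. For large $t$ this interval contains a
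subinterval of length $20$ on which $k$ is constant. Its midpoint gives the
required circle.

Letting $\sigma\downarrow\sigma_1$ in \eqref{Lam} gives
$-\frac12\log|a_0|\le\sigma_1+O(\log t)$. It remains to bound
$\sigma_1-\sigma_2$ and $\sigma_2-\sigma_3$.

Suppose that $\sigma_1-\sigma_2>30$, and let $r=e^{20-\sigma_1}$. By
\eqref{mono} there is exactly one zero $p$ in $|Z|\le r$, and $|p|<e^{-10}r$.
By the maximum principle $P=(Z-p)R$ with $|R/a_1-1|<10^{-3}$ on this disc. Use
the coordinate $u=\sqrt{Z-p}$, $|u|^2<r/2$, on the double cover. A flat
coordinate has the almost constant derivative $2R^{-1/2}$ with respect to $u$.
So $0$ is joined to $p$ by a straight segment, and
$$d\lesssim(r/|a_1|)^{1/2}=e^{\Lambda(\sigma_1-20)}.$$
The slope of $\Lambda$ on $(\sigma_2,\sigma_1)$ is $-1/2$. With \eqref{Lam}
this gives $\sigma_1-\sigma_2\le2\log(1/d)+O(\log t)$.

Suppose next that $g=\sigma_2-\sigma_3>100$, and now let $r=e^{-\sigma_3-10}$.
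There are exactly two zeros $p,p'$ in $|Z|\le r$, and both have modulus less
than $e^{20-g}r$. As before $P=(Z-p)(Z-p')R$ with $|R/a_2-1|<10^{-3}$. Put
$H=\log(r/|p-p'|)\ge g-21$. The formula
$$Z=\frac{p+p'}2+\frac{p-p'}2\cos u,\qquad u\in\C/2\pi\Z,\quad|\im u|<H,$$
parametrizes an annulus in the double cover. The preimages of $0$ have
$|\im u|\le H-g+22$, and $dZ^2/P=-du^2/R$. Rescale and rotate the flat
coordinate $z$ so that it has period $2\pi$. Then $|dz/du-1|<1/100$. Therefore
the level curves of $\im z$ which meet $\{|\im u|\le H-1\}$ are closed
geodesics. They fill a cylinder of modulus at least $(H-1)/4$ which contains
the preimages of $0$. So in all cases
$\sigma_2-\sigma_3\le4\mathfrak m+100$.
\end{proof}

\section{Billiard results}\label{billiard}

\subsection{The level changes slowly}

Fix an irrational parallelogram and its surface $M$.

\begin{theorem}\label{slow}
For $t\ge4$, $|s|\le e^t$ and $K\ge1$,
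$$\bar\mu\{(x,\theta):|n(\phi_s^\theta x)-n(x)|\ge Kt\}\lesssim K^{-1/3}.$$
\end{theorem}

Logarithmic growth was observed numerically for right triangles in \cite{WCP}.

\begin{proof}
Write $x'=\phi^\theta_sx$ and $\tau=\tau(t,\theta)$. We may assume $K\ge K_0$.
We may also assume $K\lesssim e^t$, since otherwise the set is empty. The pairs
for which $x$ or $x'$ has depth greater than $8t$ have $\bar\mu$-measure
$O(e^{-16t})$, and we discard them. For $L\ge K_0t$ let $E_L$ be the set of
remaining pairs with $L\le|n(x')-n(x)|<2L$. It suffices to prove that
$\bar\mu(E_L)\lesssim(t/L)^{1/3}$, and to sum over $L=2^kKt$, $k\ge0$.

Consider the pairs in $E_L$ with $x\in M_L$. Their $\mu$-measure is comparable
to $L\bar\mu(E_L)$. They have $x'\in M_{3L}$, and $|Z_0(x)-Z_0(x')|\ge0.4$ by
Proposition~\ref{coord}(a). By part (b) and the invariance of area, the pairs
with $|G_\tau(x)|>\frac1{10}$ or $|G_\tau(x')|>\frac1{10}$ have measure
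$O(L(t/L)^{1/3})$.

For the other pairs the spherical distance from $Z_\tau(x)$ to $Z_\tau(x')$ is
bounded below. Let $Z^\#_\tau$ be the norm of the derivative of $Z_\tau$ from
the $\tau$-metric to the spherical metric. The orbit has $\tau$-speed $e^{-t}$,
so the Cauchy--Schwarz inequality gives
$$1\lesssim e^{-t}\int_{-e^t}^{e^t}Z^\#_\tau(\phi^\theta_ux)^2\,du .$$
Since $Z_\tau$ is conformal and at most two-to-one on $M$, we have
$\int_M(Z_\tau^\#)^2\le8\pi$. So for each $\theta$ these points $x$ have area
$O(1)$. Thus $L\bar\mu(E_L)\lesssim L(t/L)^{1/3}+1$, as required.
\end{proof}

\subsection{There are many periodic orbits}

\begin{theorem}\label{many}
For all large $T$,
$$\log T\lesssim\sum_{C\bmod\gamma,\ \ell_C\le T}h_C^2\lesssim\log T .$$
\end{theorem}

The upper bound follows from \eqref{dyadic}. For the lower bound we must show
that the short circles of Lemma~\ref{local} are rare.

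Fix $t$ and use the metric of $\tau=\tau(t,\theta)$. Let $B_0(\e)$ be the set of
$(x,\theta)\in X\times\T$ such that $x$ is not the center of an embedded
Euclidean disc of radius $\e$ in $S$ without poles. For $k\ge1$ let $B_k(\e)$ be
the union of $B_0(\e)$ and the set of $(x,\theta)\in X\times\T$ with the
following property: some polygonal Jordan curve in $S$ of length less than $\e$
avoids the poles, and surrounds $x$ together with at least one and at most $k$
poles.

\begin{lemma}\label{short}
For each $k$ we have $\mu(B_k(\e))\to0$ as $\e\to0$, uniformly in $t$.
\end{lemma}

\begin{proof}
We start with $k=0$ and work in $M$. For each $\theta$, the segments of
$\tau$-length less than $3\e$ which issue from the corners and centers of $Q_0$
and $Q_1$ cover an area $O(\e^2)$. Taking $\gamma$-translates, we see that the
pairs with $x$ within $3\e$ of a vertex or a center have $\bar\mu$-measure
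$O(\e^2)$.

For any other pair the disc of radius $3\e$ about $x$ is immersed in $M$.
Suppose that two points of the disc of radius $\e$ have the same image in $S$.
The segment between them is either closed in $M$ or reversed by $\iota$. In the
second case its midpoint is a center, which we have excluded. So $x$ lies in a
cylinder $C$ of $\tau$-length less than $2\e$. This requires
$\ell_C<2\e e^t$ and $|\sin(\theta-\theta_C)|<2\e e^{-t}/\ell_C$. By
\eqref{dyadic} the measure of such pairs is at most a constant times
$$\sum_{C\bmod\gamma,\ \ell_C<2\e e^t}m_C\ell_C^2\cdot\frac{\e e^{-t}}{\ell_C}
\lesssim\e^2 .$$

Now let $k\ge1$. It suffices to prove that for small $\e$
\begin{equation}\label{induct}
\mu(B_k(\e^2))\lesssim\e+\mu(B_{k-1}(2\e)).
\end{equation}
Fix $x\in X$ and put $B=\{\theta:(x,\theta)\in B_{k-1}(2\e)\}$. Puncture $S$ at
$x$ and at the poles. Let $c$ range over the free homotopy classes of
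positively oriented Jordan curves which surround $x$ and exactly $k$ poles. Let
$\ell_c(\theta)$ be the infimum of the $\tau(t,\theta)$-lengths in $c$. It is
also the infimum over polygonal Jordan curves in $c$. Indeed, a representative
in general position which is not simple has an embedded monogon or bigon
\cite{HS}, and this can be removed without increasing the length.

We first describe the function $\ell_c$. The completed universal cover of the
punctured surface is a simply connected complex of Euclidean triangles of
finitely many shapes, with an infinite angle at every vertex. So it is
$\mathrm{CAT}(0)$, and every deck transformation has a fixed point or an axis
\cite[II.5 and II.6]{BH}. Since $c$ winds around at least two punctures, its
deck transformation fixes no point. Its axis is a broken line which makes an
angle of at least $\pi$ at each vertex it meets. This condition is affinely
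invariant, so the same line is an axis for every $\tau$. Thus there are
finitely many vectors $v_i$, independent of $\tau$, with
$$\ell_c(\theta)=\sum_i|v_i|_{\tau(t,\theta)} .$$
We have $\sum|v_i|\gtrsim1$, because a curve which is very short in the
original metric lies in a cusp or in a disc with at most one puncture. The mean
of $|v|_{\tau(t,\theta)}$ over $\theta$ is at least $|v|$, so
$\max\ell_c\gtrsim1$.

As a function of $e^{i\theta}$, the sum above is the restriction of a norm on
$\R^2$. Every such norm is within a factor $2$ of a Euclidean norm. So there
are $\theta_c$ and $a\ge b>0$, with $a\gtrsim1$, such that
$$1\le\frac{\ell_c(\theta)}
{(a^2\sin^2(\theta-\theta_c)+b^2\cos^2(\theta-\theta_c))^{1/2}}\le2 .$$
Consider only the classes for which $\ell_c<\e^2$ somewhere. They have
$b<\e^2$. On the arc $J_c=\{|\sin(\theta-\theta_c)|<\e/(4a)\}$ of $\R/\pi\Z$ we
have $\ell_c<\e$. The set $\{\ell_c<\e^2\}$ is contained in $J_c$ and has
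measure $O(\e|J_c|)$.

We claim that the sets $J_c\setminus B$ are disjoint. Let
$\theta\in J_c\cap J_{c'}$ with $c\neq c'$. Take Jordan domains whose
boundaries represent $c$ and $c'$ and are shorter than $\e$. Let $V$ be the
component of their intersection which contains $x$. It is a Jordan domain of
perimeter less than $2\e$. It cannot contain $k$ poles, for then $\partial V$
would represent both $c$ and $c'$. So if $V$ contains a pole, then
$\theta\in B$. If $V$ contains no pole, its developed image has diameter less
than $\e$, and $x$ is within $\e$ of $\partial V$. One of the two curves then
lies in the ball of radius $2\e$ about $x$. That curve surrounds a pole, so
$(x,\theta)\in B_0(2\e)$, and again $\theta\in B$. This proves the claim.

By the maximal inequality, the arcs $J_c$ which have more than half of their
measure in $B$ cover a set of measure $O(|B|)$. By the claim, the measures of
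the other arcs add up to at most $2$. Hence
$|\bigcup_c\{\ell_c<\e^2\}|\lesssim|B|+\e$. Since
$B_{k-1}(\e^2)\subset B_{k-1}(2\e)$, integration over $x$ gives \eqref{induct}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{many}]
Let $t$ be large and use the coordinate $Z_\tau$ with $L=t^7$. By
Proposition~\ref{coord}(c) the mean of $\Phi$ on the circle $|\tau|=\tanh t$ is
$O(1/t)$, and hence so is $\Phi(0)$. Let $\omega$ be the harmonic measure at
$0$ of the component of
$$\{\tau:|\tau|<\tanh t,\ \Phi(\tau)<1/10\}$$
which contains $0$. On the circle, $\omega$ is bounded by the normalized arc
length. On the rest of its support $\Phi=1/10$. Since $\Phi$ is nonnegative and
bounded by its Poisson integral, this rest has $\omega$-measure $O(1/t)$.

Let $\tau$ be in the support of $\omega$ and let $x\in X$. By
Proposition~\ref{coord}(d) the function $Z=L^3(Z_\tau-Z_\tau(x))$ identifies a
neighborhood of $x$ in $\Omega$ with $\D$. On it the $\tau$-metric is
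$|P|^{-1/2}|dZ|$, where
$$P=(1-|\tau|^2)(dZ/dz_\tau)^2 .$$
The zeros of $P$ are the poles of $S$ in this neighborhood, and they are
simple. The branched double cover is the preimage of the neighborhood in $M$.
We have $|P|\lesssim L^6e^{16t}$ and
$\int_\D|P|^{-1}\le\area(\Omega)\lesssim L$. So Lemma~\ref{local} applies and
gives
\begin{multline}\label{key}
-\log\Big|\frac{dZ_\tau}{dz_\tau}(x)\Big|+\frac12\log\frac1{1-|\tau|^2}\\
\le\sigma_*+4\mathfrak m+2\log(1/d)+O(\log t).
\end{multline}
We average \eqref{key} over $\tau$ with respect to $\omega$, and over $x\in X$.

The first term on the left is harmonic in $\tau$. Its $\omega$-average is its
value at $\tau=0$. This is bounded below, because $Z_0$ is bounded on a fixed
neighborhood of $X$. The second term is nonnegative and equals $\log\cosh t$ on
the circle. So the left side has average at least $t-O(1)$.

On the right, the average of $\sigma_*$ is at most
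$$\frac t2+18t\cdot O\Big(\frac1t+\mu\big(B_{74}(e^{-t/20})\big)\Big)
=\frac t2+o(t),$$
by Lemma~\ref{short}. There are $O(L)$ poles in $\Omega$, so for each $\tau$
and $r<1$ the points $x$ with $d<r$ have area $O(Lr^2)$. Thus $\log(1/d)$ has
average $O(\log t)$. We conclude that $\mathfrak m$ has average at least
$t/8-o(t)$.

If $m_C(\tau)\ge1$, then $(e^{-t}\ell_C)^2\le\area(C)\lesssim\ell_C$. So
$\ell_C\le e^{3t}$ for large $t$. Fixing a lift of $X$ to $Q_0$, we obtain
$$\mathfrak m\le1+\sum_{C\ni x,\ \ell_C\le e^{3t}}m_C(\tau).$$
By \eqref{poisson} we have $\int m_C(\tau)\,d\omega=m_C$. Therefore
$$t\lesssim\sum_{\ell_C\le e^{3t}}m_C\area(C\cap F)
=\sum_{C\bmod\gamma,\ \ell_C\le e^{3t}}h_C^2 .\qedhere$$
\end{proof}

\subsection{Periodic orbits imply ergodicity in almost every direction}

\begin{theorem}\label{main}
Let $Q$ be a right triangle, an isosceles triangle or a parallelogram with an
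angle outside $\pi\Q$. Then for almost every $\theta$ the billiard flow on the
invariant surface $Q\times G\theta$ is ergodic with respect to the product of
area and counting measure.
\end{theorem}

The word ``almost'' cannot be dropped. In a direction parallel to a side of the
parallelogram, $M$ splits into two invariant halves.

An ergodic flow whose orbits are null sets is conservative. So Hopf's ratio
ergodic theorem gives the following description of the returning orbits of
\cite{GT,ST}.

\begin{corollary}
For such a table and almost every $\theta$, the map of first return to the
direction $\theta$ is ergodic with respect to the transverse length. If
$\theta_1,\theta_2\in G\theta$ and $E_1,E_2\subset Q$ have positive area, then
for almost every orbit starting in the direction $\theta$
$$\lim_{T\to\infty}
\frac{\text{time up to $T$ spent in $E_1$ with direction $\theta_1$}}
{\text{time up to $T$ spent in $E_2$ with direction $\theta_2$}}
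=\frac{\area(E_1)}{\area(E_2)} .$$
\end{corollary}

To prove Theorem~\ref{main} we first show that most cylinders through a given
level stay mainly in few levels. Let $\mathcal A_J=\bigcup_{j=1}^J\mathcal C_j$.
For $K\ge2$ let $\mathcal G_{J,K}$ be the set of $C\in\mathcal A_J$ such that
$\ell_C\ge2^{\sqrt J}$ and more than half of the core curve of $C$ lies in
$M_{KJ}$.

\begin{lemma}\label{good}
We have $\sum_{C\in\mathcal G_{J,K}}m_C\lesssim KJ^2$, and every
$C\in\mathcal G_{J,K}$ has $h_C\lesssim KJ2^{-\sqrt J}$. For each $N$,
$$\limsup_{J\to\infty}\frac1J\sum_{C\in\mathcal A_J\setminus\mathcal G_{J,K}}
m_C\area(C\cap M_N)\lesssim_N K^{-1/3}.$$
\end{lemma}

\begin{proof}
If $C$ and $\gamma^iC$ both belong to $\mathcal G_{J,K}$, then some point $y$ of
the core has $y,\gamma^iy\in M_{KJ}$. So a $\gamma$-orbit has $O(KJ)$ members in
$\mathcal G_{J,K}$, and the first bound follows from \eqref{dyadic}. The level
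changes by $O(1)$ along a perpendicular segment across a cylinder. Hence a
member of $\mathcal G_{J,K}$ has half of its area in $M_{KJ+O(1)}$, which gives
$h_C\ell_C\lesssim KJ$.

By Lemma~\ref{disjoint} each $\mathcal C_j$ contributes $O_N(1)$ to the last
sum. So the cylinders with $\ell_C<2^{\sqrt J}$ are negligible. Let
$C\in\mathcal C_j$, $j\le J$, have at least half of its core outside $M_{KJ}$,
and let $(x,\theta)\in(C\cap M_N)\times I_C$. In one of the two time directions
the orbit of $x$ makes a full turn inside $C$, in a time between $\ell_C$ and
$2\ell_C$. During at least half of this time its level differs from $n(x)$ by
at least $KJ-N-O(1)$. So for large $J$ we have
$|n(\phi^\theta_sx)-n(x)|\ge KJ/2$ for a proportion at least $1/16$ of the times
$|s|\le2^{j+2}$. For fixed $j$ the sets $C\times I_C$ are disjoint. By
Theorem~\ref{slow} with $t=J$, averaged over $s$, these cylinders contribute
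$O_N(K^{-1/3})$ for each $j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Section~\ref{surface} it suffices to consider the flows $\phi^\theta$ on
$M$. The measure algebra of $M$, for an equivalent probability measure, is a
Polish space. The pairs $(\theta,E)$ such that $E$ is a nontrivial invariant
set of $\phi^\theta$ form a Borel set. Thus the set of nonergodic directions is
analytic, and in particular measurable. Because of $\gamma$ it is invariant
under the irrational rotation by $2\alpha$.

Suppose that the theorem fails. Then this set has full measure. The
Jankov--von Neumann selection theorem \cite[18.1]{K} gives a measurable function
$f:M\times\T\to\{0,1\}$ such that, for almost every $\theta$, the function
$f_\theta=f(\cdot,\theta)$ is $\phi^\theta$-invariant and not almost everywhere
constant.

Consider the weights
$$W_J(x,\theta)=\frac1J\sum_{C\in\mathcal A_J}u_C(x)1_{I_C}(\theta).$$
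Lemma~\ref{disjoint} gives $0\le W_J\le1$. Since $|I_C|\int u_C$ is a constant
multiple of $h_C^2$, Theorem~\ref{many} gives
$\int_{F\times\T}W_J\,d\mu\gtrsim1$ for large $J$. Let $W$ be a weak-$*$ limit
of a subsequence of the $W_J$. Then $W\ge0$, and the set
$$\Theta=\Big\{\theta:\int_FW(x,\theta)\,dx>0\Big\}$$
has positive measure.

Fix $N\ge1$. Let $\bar f_N(\theta)$ be the mean of $f_\theta$ on $M_N$, and put
$\Psi=(f-\bar f_N)1_{M_N}$. We will show that
\begin{equation}\label{goal}
\lim_{J\to\infty}\int|\Psi|W_J\,d\mu=0 .
\end{equation}
This implies $\int|\Psi|W\,d\mu=0$. Since $f$ takes only the values $0$ and $1$,
it follows that $\bar f_N(\theta)\in\{0,1\}$ for almost every
$\theta\in\Theta$. For these $\theta$ the function $f_\theta$ is constant on
every $M_N$, which is a contradiction.

Let $f_C(\theta)$ be the mean of $f_\theta$ on $C$. The triangle inequality,
used twice, gives
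\begin{align*}
\int|\Psi_\theta|u_C
&\le\int_{M_N}|f_\theta-f_C(\theta)|u_C
+|f_C(\theta)-\bar f_N(\theta)|\int_{M_N}u_C\\
&\le2\int_{M_N}|f_\theta-f_C(\theta)|u_C+|\langle\Psi_\theta,u_C\rangle| .
\end{align*}
So the integral in \eqref{goal} is at most $2R_J+A_J(\Psi)$, where
\begin{align*}
R_J&=\frac1J\sum_{C\in\mathcal A_J}\int_{I_C}\int_{M_N}
|f_\theta-f_C(\theta)|u_C\,dx\,d\theta,\\
A_J(\Psi)&=\frac1J\sum_{C\in\mathcal A_J}\int_{I_C}
|\langle\Psi_\theta,u_C\rangle|\,d\theta .
\end{align*}

We first show that $R_J\to0$. Put
$$D_r(x,\theta)=\sup_{0<\rho\le r}\frac1\rho\int_{-\rho}^{\rho}
|f_\theta(\phi_s^{\theta+\pi/2}x)-f_\theta(x)|\,ds .$$
Then $D_r\le2$. By Lebesgue's density theorem $D_r\to0$ almost everywhere as
$r\to0$. Let $\theta\in I_C$ make an angle $\vartheta>0$ with $C$. All orbit
segments which cross $C$ have the same length. Starting at $x\in C$, draw the
segment perpendicular to $\theta$ of length $\ell_C\sin\vartheta\le h_C/4$,
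toward the core. It stays in $C$ and, apart from its endpoints, meets each
crossing orbit segment exactly once. So for almost every $x$ the mean of
$f_\theta$ on this segment is $f_C(\theta)$, and
$$|f_\theta(x)-f_C(\theta)|\le D_{h_C}(x,\theta).$$
Let $r_J$ be the largest width in $\mathcal G_{J,K}$. Since $W_J\le1$, the
cylinders of $\mathcal G_{J,K}$ contribute at most
$\int_{M_N\times\T}D_{r_J}\,d\mu$ to $R_J$. For fixed $K$ this tends to $0$, by
Lemma~\ref{good}. By the same lemma the other cylinders contribute
$O_N(K^{-1/3})$ in the limit. As $K$ is arbitrary, $R_J\to0$.

It remains to show that $A_J(\Psi)\to0$. The expression $A_J$ is a seminorm,
and it is bounded by the norm of $L^1(\mu)$ because $W_J\le1$. We can
approximate $\Psi$ in $L^1(\mu)$ by finite sums of products
$\psi(x)\chi(\theta)$, where $|\chi|\le1$ and $\psi$ is as in
Lemma~\ref{bessel}. So it suffices to show that for such $\psi$
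$$\frac1J\sum_{C\in\mathcal A_J}m_C|\langle\psi,u_C\rangle|\to0 .$$
The cylinders outside $\mathcal G_{J,K}$ contribute $O_\psi(K^{-1/3})$ in the
limit. By the Cauchy--Schwarz inequality and Lemma~\ref{good}, the cylinders in
$\mathcal G_{J,K}$ contribute at most a constant times
$$\frac{(KJ^2)^{1/2}}J
\Big(\sum_{\ell_C\ge2^{\sqrt J}}m_C\langle\psi,u_C\rangle^2\Big)^{1/2}.$$
The first factor is $K^{1/2}$, and the second tends to $0$ by
Lemma~\ref{bessel}. Letting $J\to\infty$ and then $K\to\infty$ proves
\eqref{goal}, and with it the theorem.
\end{proof}

\begin{thebibliography}{WCP}
\footnotesize

\bibitem[AB]{AB} L.~Ahlfors and L.~Bers, {\it Riemann's mapping theorem for
variable metrics,} Ann.\ of Math.\ 72 (1960) 385--404.

\bibitem[BH]{BH} M.~Bridson and A.~Haefliger, {\it Metric spaces of
non-positive curvature,} Springer, Berlin, 1999.

\bibitem[CHK]{CHK} B.~Cipra, R.~Hanson and A.~Kolan, {\it Periodic trajectories
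in right-triangle billiards,} Phys.\ Rev.\ E 52 (1995) 2066--2071.

\bibitem[D]{D1} P.~Duren, {\it Univalent functions,} Springer, New York, 1983.

\bibitem[EKZ]{EKZ} A.~Eskin, M.~Kontsevich and A.~Zorich, {\it Sum of Lyapunov
exponents of the Hodge bundle with respect to the Teichm\"uller geodesic flow,}
Publ.\ Math.\ IH\'ES 120 (2014) 207--333.

\bibitem[FU]{FU} K.~Fr\k{a}czek and C.~Ulcigrai, {\it Non-ergodic $\Z$-periodic
billiards and infinite translation surfaces,} Invent.\ Math.\ 197 (2014)
241--298.

\bibitem[GT]{GT} E.~Gutkin and S.~Troubetzkoy, {\it Directional flows and
strong recurrence for polygonal billiards,} in International Conference on
Dynamical Systems (Montevideo), F.~Ledrappier et al., eds.\ (1996) 21--45.

\bibitem[HS]{HS} J.~Hass and P.~Scott, {\it Intersections of curves on
surfaces,} Israel J.\ Math.\ 51 (1985) 90--120.

\bibitem[HHW]{HHW} W.~P.~Hooper, P.~Hubert and B.~Weiss, {\it Dynamics on the
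infinite staircase,} Discrete Contin.\ Dyn.\ Syst.\ 33 (2013) 4341--4347.

\bibitem[HW]{HW} P.~Hubert and B.~Weiss, {\it Ergodicity for infinite periodic
translation surfaces,} Compos.\ Math.\ 149 (2013) 1364--1380.

\bibitem[K]{K} A.~Kechris, {\it Classical descriptive set theory,} Springer,
New York, 1995.

\bibitem[KMS]{KMS} S.~Kerckhoff, H.~Masur and J.~Smillie, {\it Ergodicity of
billiard flows and quadratic differentials,} Ann.\ of Math.\ 124 (1986)
293--311.

\bibitem[MT]{MT} A.~M\'alaga Sabogal and S.~Troubetzkoy, {\it Unique ergodicity
for infinite area translation surfaces,} arXiv:1908.04019.

\bibitem[MW]{MW} Y.~Minsky and B.~Weiss, {\it Nondivergence of horocyclic flows
on moduli space,} J.\ Reine Angew.\ Math.\ 552 (2002) 131--177.

\bibitem[O1]{O1} OpenAI, {\it Ergodicity of triangular billiards with an
irrational angle,} preprint, September 2026, github.com/openai/math.

\bibitem[O2]{O2} OpenAI, {\it Weak mixing of triangular billiards with an
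irrational angle,} preprint, October 2026, github.com/openai/math.

\bibitem[RT]{RT} D.~Ralston and S.~Troubetzkoy, {\it Ergodic infinite group
extensions of geodesic flows on translation surfaces,} arXiv:1201.3738.

\bibitem[ST]{ST} J.~Schmeling and S.~Troubetzkoy, {\it Inhomogeneous
Diophantine approximation and angular recurrence for polygonal billiards,}
arXiv:math/0105150.

\bibitem[Tr]{Tr} S.~Troubetzkoy, {\it Periodic billiard orbits in right
triangles II,} arXiv:math/0505637.

\bibitem[V]{V} F.~Valdez, {\it Infinite genus surfaces and irrational polygonal
billiards,} Geom.\ Dedicata 143 (2009) 143--154.

\bibitem[WCP]{WCP} J.~Wang, G.~Casati and T.~Prosen, {\it Nonergodicity and
localization of invariant measure for two colliding masses,} Phys.\ Rev.\ E 89
(2014) 042918.

\bibitem[Z]{Z} A.~Zygmund, {\it Trigonometric series,} 2nd ed., Cambridge
University Press, Cambridge, 1959.

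\end{thebibliography}
\end{document}
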